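\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ddc}{\sqrt{-1}\partial\bar\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\UU}{\mathsf U}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\FS}{\mathrm{FS}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Rea}{Re}
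\DeclareMathOperator{\Ima}{Im}
\title{Aubin's continuity path on K-unstable Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
On a K-unstable Fano manifold $X$, Aubin's continuity path
$\Ric\omega_t=t\omega_t+(1-t)\alpha$ stops at a time $R<1$. Limits at this
time have been constructed along subsequences. We prove that the whole path
converges, in every dimension and for every K\"ahler form $\alpha$. The limit
is a twisted K\"ahler--Einstein metric on a $\Q$-Fano variety $W$, and its
twisting current comes from a rational map $W\dashrightarrow X$. Neither the
variety nor the map depends on $\alpha$. The volume forms $\omega_t^n$
converge to a measure whose support is exactly the minimal optimal
destabilizing center $Z$ of $X$, and the limit metric depends only on
$\alpha|_Z$. We determine the limiting equation on the two K-unstable
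del Pezzo surfaces, with no symmetry assumption on $\alpha$.
\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to determine what happens at the end of Aubin's
continuity path when the path cannot reach a K\"ahler--Einstein metric. We
show that it has a single geometric limit, and we describe that limit in
algebraic terms.

Let $X$ be a Fano manifold of dimension $n$, and let $\alpha\in2\pi c_1(X)$ be
a K\"ahler form. Aubin's path \cite{Aubin} is the family of equations
\begin{equation}\label{eq:path}
\Ric\omega_t=t\omega_t+(1-t)\alpha,\qquad \omega_t\in2\pi c_1(X).
\end{equation}
The supremum $R=R(X)>0$ of the times $t\leq1$ at which it is solvable does not
depend on $\alpha$ \cite{Sz1}. It equals $\min\{\delta(X),1\}$
\cite{BBJ,CRZ}, where
\[
\delta(X)=\inf_F\frac{A(F)}{S(F)},\qquad
S(F)=\frac1{(-K_X)^n}\int_0^\infty\vol(-K_X-xF)\,dx .
\]
Here $F$ runs over prime divisors over $X$, and $A(F)$ is the log discrepancy.
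Throughout the paper $X$ is K-unstable, that is, $R<1$. Equation
\eqref{eq:path} is then solvable exactly for $0\leq t<R$. The solution is
unique and depends smoothly on $(t,\alpha)$ \cite{Aubin,BM}.

The behaviour of $\omega_t$ as $t\to R$ has been studied since Nadel
\cite{Nadel} attached multiplier ideals to divergent subsequences. Shi--Zhu
\cite{SZ} and Li \cite{Li} described limits on toric manifolds with invariant
data. In general, Sz\'ekelyhidi \cite{Sz2} proved the partial $C^0$ estimate
along the path. Datar--Sz\'ekelyhidi \cite{DaSz} used it to show that every
sequence $t_j\to R$ has a subsequence converging to a $\Q$-Fano variety, with a
singular metric solving $\Ric\omega=R\omega+(1-R)\beta$ for a positive current
$\beta$; see also Ross--Sz\'ekelyhidi \cite{RS}. These results leave open
whether the limit depends on the subsequence, and how it depends on $\alpha$.
For the K\"ahler--Ricci flow, uniqueness of the limit is a theorem of
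Chen--Sun--Wang \cite{CSW}.

On the algebraic side, Blum--Liu--Zhou \cite{BLZ} proved that $X$ has a unique
twisted K-polystable degeneration; see also Liu--Xu--Zhuang \cite{LXZ}. Their
theorem concerns the variety alone. The current $\beta$, the metric and the
Gromov--Hausdorff limit do not enter it. Zhuang \cite{Zhuang} proved that
there is a smallest center among the valuations computing $\delta(X)$, the
\emph{minimal optimal destabilizing center}. We use neither theorem in our
proofs.

To state our result, fix the integer $m$ of Theorem~\ref{thm:compactness} and a
basis $e=(e_0,\dots,e_N)$ of $H^0(X,-mK_X)$, and regard $X$ as a subvariety of
$\PP^N$. We write Hermitian metrics on anticanonical bundles as $e^{-\phi}$,
and also regard them as volume forms. Then
\[
\alpha=\ddc\psi_\alpha,\qquad \psi_\alpha=\tfrac1m\log|e|^2+f_\alpha,
\]
where $f_\alpha\in C^\infty(X)$ has mean zero for a fixed volume form.

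A \emph{quasimap} $(W,\tau)$ to $X$ consists of a $\Q$-Fano variety $W$ with
$-mK_W$ Cartier and a nonzero vector $\tau\in H^0(W,-mK_W)^{N+1}$, taken up to
scale, such that the rational map $\pi=[\tau]$ has image in $X$. The components
of $\tau$ may have common zeros, even along a divisor. The name is borrowed
from \cite{CKM}. An isomorphism of quasimaps is an isomorphism of varieties
that matches the vectors up to scale. Put
\[
W^\circ=W_{\reg}\setminus\{\tau=0\},\qquad
\psi_{\alpha,\tau}=\tfrac1m\log|\tau|^2+f_\alpha\circ\pi .
\]
On $W^\circ$ we have $\ddc\psi_{\alpha,\tau}=\pi^*\alpha$. Being locally
bounded above, $\psi_{\alpha,\tau}$ extends to a plurisubharmonic (psh) weight
on $-K_W$. An \emph{$\alpha$-Einstein metric} on $(W,\tau)$ is a current
$\omega=\ddc\phi$, with $\phi$ a continuous psh weight on $-K_W$, such that
\begin{equation}\label{eq:einstein}
\omega^n=e^{-R\phi-(1-R)\psi_{\alpha,\tau}} .
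\end{equation}

\begin{theorem}[The limit of the continuity path]\label{thm:main}
Let $X$ be a K-unstable Fano manifold. There is a quasimap $(W,\tau)$ to $X$,
depending only on $X$ up to isomorphism, with the following properties. Let
$Z\subset X$ be the closure of $\pi(W^\circ)$.
\begin{enumerate}[font=\normalfont\bfseries]
\item \textbf{\upshape Convergence.} For every K\"ahler form
$\alpha\in2\pi c_1(X)$, the quasimap has an $\alpha$-Einstein metric
$\omega_\infty$, unique up to $\Aut(W,\tau)$ and smooth on $W^\circ$. As
$t\to R$, without passing to a subsequence, $(X,\omega_t)$ converges in the
Gromov--Hausdorff sense to the metric completion of $(W^\circ,\omega_\infty)$,
which is homeomorphic to $W$. There are embeddings $\iota_t:X\to\PP^N$, given
by orthonormal bases, such that $\iota_t(X)\to W$ in the Hilbert scheme and
\[
(\iota_t)_*\omega_t\to\omega_\infty,\qquad \iota_t^{-1}\to\pi
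\]
smoothly on compact subsets of $W^\circ$.
\item \textbf{\upshape Dependence on the twisting form.} The same limit is
obtained from the solutions with parameters $(t_j,\alpha_j)$ whenever
$t_j\to R$ and $\alpha_j\to\alpha$ smoothly. Up to $\Aut(W,\tau)$, the metric
$\omega_\infty$ depends only on the restriction of $\alpha$ to $Z$.
\item \textbf{\upshape Test configuration.} The variety $W$ is the central
fibre of a special test configuration $\mathcal X$ for $X$, and $\pi$ is the
restriction of the projection $\mathcal X\dashrightarrow X$. The valuation
induced by $\mathcal X$ computes $\delta(X)$ and has center $Z\neq X$.
\item \textbf{\upshape Concentration of volume.} The measures $\omega_t^n$
converge weakly on $X$ to $\pi_*\omega_\infty^n$, whose support is $Z$. The
center of every prime divisor over $X$ computing $\delta(X)$ contains $Z$. Thus
$Z$ is the minimal optimal destabilizing center.
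\end{enumerate}
\end{theorem}

We outline the proof. The strategy is the one by which Li--Wang--Zheng
\cite{LWZ}, following Chen--Sun--Wang \cite{CSW}, prove uniqueness of limits of
the Calabi flow on polarized surfaces. Orthonormal bases turn the family of
metrics into a path in one orbit of a reductive group, and the Hilbert
polynomial shows that the limiting bases are complete. The set of limit points
is connected. Uniqueness of the canonical metric on each fixed limit, together
with reductivity of its stabilizer, then confines this set to one orbit of the
unitary group. Related slice arguments for conical metrics appear in
\cite{LWX}.

For \eqref{eq:path} the Hilbert scheme is not a sufficient parameter space. The
limiting equation involves the current $\beta$, which a priori ranges over an
infinite-dimensional set. Datar--Sz\'ekelyhidi approximate it by finitely many
divisors. We instead record the matrix $B_t$ that expresses the fixed basis $e$
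in an orthonormal basis at time $t$. Projective limits of $B_t$ are singular
matrices. Each of them defines a vector $\tau$, which determines $\beta$
exactly. Since $\alpha$ is strictly positive, vector fields that annihilate
$\beta$ also fix $\tau$ up to scale. The enlarged point therefore has a
reductive stabilizer.

Two further arguments are needed. Changing $\alpha$ changes the Ding functional
by a bounded amount, and we use this to show that the limit orbit cannot jump
as $\alpha$ varies. The resulting continuity in $\alpha$ forces all almost
minimizers of the Ding functional to have the same limiting measure. Testing
this on the geodesic ray of an optimal divisor identifies $Z$.

We prove no rate of convergence, and we do not claim that the test
configuration or Nadel's multiplier ideals are unique.

Section~\ref{sec:prelim} recalls compactness and treats Einstein metrics on a
fixed quasimap. Section~\ref{sec:limits} identifies subsequential limits with
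points of a projective parameter space. Section~\ref{sec:convergence} proves
parts (1)--(3), and Section~\ref{sec:center} proves part (4).
Section~\ref{sec:examples} contains the examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and terminology}

We write $V=(2\pi)^n(-K_X)^n$, $G=GL(N+1,\C)$ and $\UU=U(N+1)$. The homogeneous
coordinates on $\PP^N$ are $\xi=(\xi_0,\dots,\xi_N)$, and
$\omega_{\FS}=\ddc\log|\xi|^2$. A $\Q$-Fano variety is a projective klt variety
with ample anticanonical divisor. For $t>0$ we normalize the weight of
$\omega_t=\ddc\phi_t$ by
\begin{equation}\label{eq:MA}
\omega_t^n=e^{-t\phi_t-(1-t)\psi_\alpha}.
\end{equation}
For $\omega=\ddc\phi$, sections of $-mK$ carry the norm
$\|s\|^2=\int|s|^2e^{-m\phi}\omega^n$.

The Monge--Amp\`ere energy $E$ is the primitive of
$\phi\mapsto(\ddc\phi)^n$ divided by the total volume, so that
$E(\phi+c)=E(\phi)+c$. The twisted Ding functional is
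\[
D_{t,\psi}(\phi)=-E(\phi)-\frac1t\log\int e^{-t\phi-(1-t)\psi}.
\]

\subsection{Geometric compactness}

For $t\geq R/2$ we have $\Ric\omega_t\geq\frac R2\omega_t$, whatever $\alpha$
is. Myers' theorem bounds the diameter, so the following result applies.

\begin{theorem}[\cite{DoSun,Sz2}, {\cite[Theorems 1.1--1.2]{LS}}]
\label{thm:compactness}
There are $m$ and $C$, depending only on $X$, such that $-mK_X$ is very ample
and the following holds. Let $\omega=\ddc\phi\in2\pi c_1(X)$ be K\"ahler with
$\Ric\omega\geq\frac R2\omega$, and let $s$ be an orthonormal basis of
$H^0(X,-mK_X)$. Then $\rho=|s|^2e^{-m\phi}$ satisfies $C^{-1}\leq\rho\leq C$,
and $|\nabla s_i|\leq C$.

Every sequence of such data has a subsequence with a Gromov--Hausdorff limit,
along which the embeddings $\iota=[s]$ converge uniformly to a homeomorphism
from that limit onto a normal projective variety $W$. The images $\iota(X)$
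converge to $W$ as cycles.
\end{theorem}

In particular, the function $u=-\frac1m\log\rho$ is uniformly bounded and
uniformly Lipschitz, and
\begin{equation}\label{eq:partial}
\phi=\tfrac1m\log|s|^2+u,\qquad \iota^*\omega_{\FS}\leq C\omega .
\end{equation}

\subsection{Einstein metrics on a fixed quasimap}

We use Berndtsson's convexity and uniqueness theorems \cite{Berndtsson}, which
were extended to singular varieties in \cite{BBEGZ}. The twisted form below is
that of \cite[Section 2]{DaSz}, with zero soliton field.

\begin{theorem}\label{thm:berndtsson}
Let $W$ be $\Q$-Fano and $0<t<1$. Let $\psi$ be a psh weight on $-K_W$ such
that $e^{-t\phi-(1-t)\psi}$ has finite mass for bounded $\phi$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The functional $D_{t,\psi}$ is convex along bounded geodesics. It is
minimized by every continuous psh solution of
$(\ddc\phi)^n=e^{-t\phi-(1-t)\psi}$.
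\item If $\omega$ and $\omega'$ are the curvatures of two such solutions, there
is a holomorphic vector field $w$ whose contraction with $\ddc\psi$ vanishes,
such that $\Ima w$ preserves $\omega$ and $\exp(\Rea w)^*\omega'=\omega$.
\end{enumerate}
\end{theorem}

\begin{lemma}[Automorphisms]\label{lem:aut}
Suppose that $(W,\tau)$ has an $\alpha$-Einstein metric, and put
$H=\Aut(W,\tau)$. For $\psi=\psi_{\alpha,\tau}$, the field $w$ in
Theorem~\ref{thm:berndtsson} belongs to $\Lie H$. The group $H$ is reductive
and acts transitively on the $\alpha$-Einstein metrics.
\end{lemma}

\begin{proof}
On $W^\circ$ the contraction of $w$ with $\pi^*\alpha$ vanishes. Since $\alpha$
is positive definite, $d\pi(w)=0$. Let $a$ be an element of the complex flow of
$w$. Then $\pi\circ a=\pi$, so $a^*\tau=q\tau$ for a meromorphic function $q$,
and
\[
a^*\psi-\psi=\tfrac1m\log|q|^2 .
\]
The flow preserves the closed current $\ddc\psi$. Hence $q$ has no zeros or
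poles on $W_{\reg}$, and it is constant because $W$ is normal. Thus
$w\in\Lie H$.

Elements of $H$ change $\psi$ by constants, so they permute the
$\alpha$-Einstein metrics. They do so transitively by
Theorem~\ref{thm:berndtsson}(b). Fix one such metric $\omega$, and let
$H_\omega$ be its stabilizer. This group is compact, because it preserves the
$L^2$ product on a very ample pluri-anticanonical system up to scale. Given
$h\in H$, apply (b) to $\omega'=h^*\omega$. We get
$h\exp(\Rea w)\in H_\omega$ with $\Ima w\in\Lie H_\omega$. Therefore $H$ is the
complexification of $H_\omega$.
\end{proof}

To compare different forms $\alpha$ we need some pluripotential theory. Let
$\omega_0=\ddc\phi_0$ be an $\alpha$-Einstein metric. Up to a bounded factor,
the finite measure $\mu=\omega_0^n$ has analytic singularities. It therefore
has an $L^p$ density on a resolution for some $p>1$; that is, it is tame in the
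sense of \cite{BBEGZ}. We use the following facts about the space
$\mathcal E^1$ of finite energy weights on $-K_W$.
\begin{enumerate}[label=(F\arabic*)]
\item Bounded geodesics are geodesics for the metric $d_1$, and $E$ is affine
along them. A $d_1$-bounded set is relatively compact in $L^1$, and
$\sup(\phi-\phi_0)$ is bounded on it. The energy $E$ is upper semicontinuous in
$L^1$. Convergence in $d_1$ is equivalent to convergence in $L^1$ together with
convergence of $E$ \cite{BBEGZ,Darvas,DG}.
\item On a $d_1$-bounded set, $\phi\mapsto e^{-(\phi-\phi_0)}$ is bounded and
continuous from $L^1$ to $L^q(\mu)$, for every finite $q$ \cite{BBEGZ}.
\item A weight in $\mathcal E^1$ whose Monge--Amp\`ere measure has an $L^p$
density on a fixed resolution, with $p>1$, is continuous. Its oscillation is
bounded in terms of the $L^p$ norm \cite{EGZ,BBEGZ}.
\item A minimizer of $D_{R,\psi_{\alpha,\tau}}$ on $\mathcal E^1$ solves
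\eqref{eq:einstein} after a constant is added. This is the variational argument
of \cite[Section 4]{BBEGZ}, which uses only tameness of the measure.
\end{enumerate}

The next proof is the properness argument of Darvas--Rubinstein \cite{DR}.

\begin{proposition}[Bounded changes of the twist]\label{prop:bounded}
Let $\omega_j$, $j\geq0$, be $\alpha_j$-Einstein metrics on one quasimap
$(W,\tau)$, with the functions $f_{\alpha_j}$ uniformly bounded. After each
$\omega_j$ is pulled back by a suitable element of $H$, the weights $\phi_j$ in
\eqref{eq:einstein} satisfy $|\phi_j-\phi_0|\leq C$. In particular their $L^2$
products on $H^0(W,-mK_W)$ are uniformly equivalent.
\end{proposition}

\begin{proof}
Write $D_j=D_{R,\psi_{\alpha_j,\tau}}$. For now, normalize all weights by
$E=E(\phi_0)$. Pullback, followed by this normalization, is an action of $H$ by
$d_1$-isometries. An element of $H$ changes $D_0$ by a constant and permutes
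its minimizers, so it preserves $D_0$. Since $|D_j-D_0|\leq C$ and $\phi_j$
minimizes $D_j$,
\[
D_0(\phi_j)\leq D_0(\phi_0)+2C .
\]

Move $\phi_j$ by $H$ so that $\ell_j=d_1(\phi_0,\phi_j)$ is within $1$ of the
distance from $\phi_0$ to $H\phi_j$. Suppose that $\ell_j\to\infty$ along a
subsequence. Let $\chi_j$ be the point at distance $3$ from $\phi_0$ on the
geodesic to $\phi_j$. By convexity,
\[
D_0(\chi_j)\leq D_0(\phi_0)+6C/\ell_j .
\]
Pass to an $L^1$ limit $\chi$. By (F2) the integral terms of $D_0$ converge,
and by (F1) we have $E(\chi)\geq E(\phi_0)$. As $\phi_0$ is a minimizer,
equality holds and $\chi$ is a minimizer too. Thus $\chi_j\to\chi$ in $d_1$. By
(F2)--(F4) and Lemma~\ref{lem:aut}, $\chi=h\phi_0$ for some $h\in H$. Then
\[
d_1(\phi_0,h^{-1}\phi_j)=d_1(\chi,\phi_j)\leq\ell_j-3+o(1),
\]
which contradicts the choice of $\phi_j$. So the $\ell_j$ are bounded.

The density of $\omega_j^n$ with respect to $\mu$ is
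$e^{-R(\phi_j-\phi_0)}$ times a bounded function and a normalizing constant.
That constant is bounded because $\sup(\phi_j-\phi_0)$ is bounded. By (F2),
H\"older's inequality and (F3), the oscillation of $\phi_j-\phi_0$ is bounded.
Finally, the fixed total mass bounds the additive constant prescribed by
\eqref{eq:einstein}.
\end{proof}

\section{Polarization and the limiting twist}\label{sec:limits}

We attach to each solution of \eqref{eq:path} a point of a projective variety,
and show that limit points retain both the equation and the metric geometry.

\subsection{The parameter space}

Let $\Hilb$ be the Hilbert scheme of $X\subset\PP^N$. The group $G$ acts on
\[
\mathcal P=\Hilb\times\PP\bigl(\operatorname{Mat}_{N+1}(\C)\bigr),\qquad
g\cdot(W,[B])=(gW,[Bg^{-1}]).
\]
Scalars act trivially. The Pl\"ucker and Segre maps embed $\mathcal P$
equivariantly in the projective space of a representation of $G$. Put
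$p_0=(X,[I])$. Given a solution of \eqref{eq:path} and an orthonormal basis
$s$, write $e=Bs$ and $\iota=[s]$. The associated point is
\begin{equation}\label{eq:point}
p=(\iota(X),[B])=B^{-1}p_0\in Gp_0 .
\end{equation}
The inverse of $\iota$ is $[\xi]\mapsto[B\xi]$. Changing the orthonormal basis
moves $p$ by $\UU$.

We call $(W,[B])\in\mathcal P$ an \emph{$\alpha$-Einstein point} if:
\begin{itemize}
\item $W$ is $\Q$-Fano and $\mathcal O_W(1)\simeq-mK_W$;
\item the coordinates $\xi$ form a basis of $H^0(W,-mK_W)$;
\item $\tau=B\xi$ defines a quasimap to $X$, and this quasimap has an
$\alpha$-Einstein metric for which $\xi$ is orthonormal up to a common factor.
\end{itemize}

\begin{lemma}[Einstein points]\label{lem:points}
An $\alpha$-Einstein point $p$ has reductive stabilizer in $G$, and it
determines its metric. If $gp$ is also $\alpha$-Einstein, then $gp\in\UU p$.
\end{lemma}

\begin{proof}
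The embedding is given by a complete linear system. Hence $\Stab_G(p)$ is an
extension of $H=\Aut(W,\tau)$ by the scalars, and it is reductive by
Lemma~\ref{lem:aut}.

Let $\omega$ and $\omega'$ be metrics associated with $p$ and $gp$. The map $g$
is an isomorphism of quasimaps, so $g^*\omega'$ is $\alpha$-Einstein on
$(W,\tau)$. By Lemma~\ref{lem:aut} there is $a=\exp(\Rea w)\in H$ with
$(ga)^*\omega'=\omega$. Then $ga$ identifies two bases that are orthonormal up
to scale. It is therefore a multiple of a unitary matrix, and
$gp=gap\in\UU p$.

Now take $g=I$. Since $\Ima w$ preserves $\omega$, the element $a$ is
represented by a positive Hermitian matrix. It is also a multiple of a unitary
matrix, so it is scalar. Thus $\omega'=\omega$.
\end{proof}

\subsection{Identification of limit points}

The existence of a limiting twisted Einstein metric is due to
Datar--Sz\'ekelyhidi \cite{DaSz}. We need to express its twisting current
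through $B$, so we give the argument in full.

\begin{proposition}\label{prop:limit}
Let $\omega_j$ solve \eqref{eq:path} with parameters $t_j\to R$ and
$\alpha_j\to\alpha$ in $C^\infty$. Suppose that associated points
$p_j=(\iota_j(X),[B_j])$ converge to $p=(W,[B])$. Then $p$ is an
$\alpha$-Einstein point. Its metric $\omega$ is smooth on $W^\circ$, and
$(\iota_j)_*\omega_j\to\omega$ and $\iota_j^{-1}\to\pi$ smoothly on compact
subsets of $W^\circ$. Moreover $\omega_j^n\to\pi_*\omega^n$ weakly on $X$.
\end{proposition}

\begin{proof}
The point $p$ will determine $\omega$ by Lemma~\ref{lem:points}, so we may pass
to subsequences. Write $b_j=\|B_j\|$ and $\widehat B_j=B_j/b_j$. We may assume
that $\widehat B_j\to B$.

\smallskip\noindent\textit{Step 1: the variety and the vector $\tau$.}
By Theorem~\ref{thm:compactness}, the scheme $W$ is generically reduced and its
reduction is normal. As $W$ lies in the closure of the orbit of $X$, it is the
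special fibre of a flat family over a smooth curve with general fibre $X$.
Hironaka's lemma \cite[III.9.12]{Hartshorne} shows that $W$ is reduced, hence
normal.

Let $l$ be a linear form with coefficient vector of length one. The
corresponding section has $L^2$ norm one on $X$, and its pointwise squared norm
is $\rho_j|l(\xi)|^2/|\xi|^2$. Since $\rho_j\leq C$, the form $l$ cannot vanish
on $W$. So $W$ spans $\PP^N$, and $\tau=B\xi$ is not identically zero on $W$.
Passing to the limit in $\iota_j^{-1}=[\widehat B_j\xi]$ shows that $[\tau]$
takes values in $X$.

\smallskip\noindent\textit{Step 2: the anticanonical bundle.}
Near each point of $W_{\reg}$, the varieties $\iota_j(X)$ are graphs converging
to $W$. Use them to define holomorphic coordinates $z$ on a fixed ball, on
which we may assume that $\xi_0\neq0$. Put $y_j=\xi/\xi_0$ on the $j$th graph,
so that $y_j\to y$. Let $\gamma_j$ be the coefficient of the first basis
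section in the frame $(\partial_{z_1}\wedge\dots\wedge\partial_{z_n})^{m}$. It
has no zeros. Put $\widehat\gamma_j=b_j^{1-t_j}\gamma_j$.

By \eqref{eq:MA} and \eqref{eq:partial}, the density of $\omega_j^n$ in these
coordinates is $e^{-g_j}$, where
\begin{equation}\label{eq:density}
g_j=\tfrac1m\log|\widehat\gamma_j|^2
+t_j\Bigl(\tfrac1m\log|y_j|^2+u_j\Bigr)
+(1-t_j)\Bigl(\tfrac1m\log|\widehat B_jy_j|^2+f_{\alpha_j}\circ\iota_j^{-1}\Bigr).
\end{equation}
The inequality in \eqref{eq:partial} gives $g_j\leq C$. Together with
$\int e^{-g_j}\leq V$, this bounds $g_j$ in $L^1$. The last two terms of
\eqref{eq:density} are bounded in $L^1_{\mathrm{loc}}$, because
$\widehat B_jy_j\to By\not\equiv0$. Hence the pluriharmonic functions
$\log|\widehat\gamma_j|$ are locally uniformly bounded.

After passing to a subsequence, $\widehat\gamma_j$ converges to a nowhere
vanishing function in each of countably many charts. The factor $b_j^{1-t_j}$
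is the same in all charts. The limits therefore define an isomorphism
$\mathcal O_W(1)\simeq-mK_W$ on $W_{\reg}$, which extends to $W$ by normality.

\smallskip\noindent\textit{Step 3: the equation.}
The functions $u_j$ are uniformly Lipschitz, and the limit of the $\iota_j$ is
a homeomorphism. So a subsequence converges uniformly to a continuous function
$u$ on $W$. Regard $\xi$ as a vector of sections of $-mK_W$ by Step 2, and put
$\phi=\frac1m\log|\xi|^2+u$. This is a continuous psh weight. By
\eqref{eq:density}, the volume forms $\omega_j^n$ converge locally uniformly on
$W^\circ$ to $e^{-R\phi-(1-R)\psi_{\alpha,\tau}}$.

On compact subsets of $W^\circ$, the metrics $\omega_j$ are bounded below by
\eqref{eq:partial} and have bounded determinant. They are thus uniformly
equivalent to a fixed metric. In particular $\Delta u_j$ is bounded, so $u_j$
and $g_j$ are bounded in H\"older norms. The $C^{2,\gamma}$ estimate of
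\cite{Wang} and Schauder theory give smooth convergence to
$\omega=\ddc\phi$ on $W^\circ$.

A bounded psh weight has total Monge--Amp\`ere mass $V$ and puts no mass on
$W\setminus W^\circ$. So \eqref{eq:einstein} holds on $W$, and no volume is
lost in the limit. Since $\psi_{\alpha,\tau}$ is locally bounded above,
$e^{-\phi}$ has finite mass. This means that $W$ is klt \cite{EGZ}, hence
$\Q$-Fano. As no volume is lost and $\iota_j^{-1}\to\pi$ on $W^\circ$, we also
get $\omega_j^n\to\pi_*\omega^n$.

\smallskip\noindent\textit{Step 4: completeness of the basis.}
The sections are uniformly bounded and no volume is lost, so $\xi$ is
orthonormal for $\omega$, up to the scale chosen in Step 2. Kawamata--Viehweg
vanishing and equality of Hilbert polynomials give
\[
h^0(W,-mK_W)=\chi(W,\mathcal O(1))=\chi(X,-mK_X)=N+1 .
\]
Thus $\xi$ is a basis.
\end{proof}

\subsection{The limiting distance}

\begin{proposition}\label{prop:distance}
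In Proposition~\ref{prop:limit}, the spaces $(X,\omega_j)$ converge in the
Gromov--Hausdorff sense to the metric completion of $(W^\circ,\omega)$. This
completion is homeomorphic to $W$.
\end{proposition}

\begin{proof}
Let $d$ be the distance on $W$ obtained from a subsequence in
Theorem~\ref{thm:compactness}. Let $d^\circ$ be the length distance of
$(W^\circ,\omega)$. Smooth convergence gives $d\leq d^\circ$. As $W^\circ$ is
dense, it remains to prove the opposite inequality.

Choose a homogeneous polynomial $\sigma$ of degree $k$ that vanishes on
$W\setminus W^\circ$ but not on $W$. Scale it so that
$v=\log(|\sigma|^2/|\xi|^{2k})\leq-2$. Regard $v$ as a function on $X$ through
$\iota_j$. By \eqref{eq:partial}, $\Delta_{\omega_j}v\geq-C$. Integration by
parts gives
\[
\int_X|\nabla\log(-v)|^2\,\omega_j^n=\int_X\frac{\Delta v}{v}\,\omega_j^n\leq C .
\]
To justify this, first replace $v$ by $\log(e^v+\epsilon)$ and then let
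$\epsilon\to0$.

Take $x,x'\in W$ with $\sigma(x),\sigma(x')\neq0$, and a small $r>0$. Consider
the $r$-balls about approximating points in $(X,\omega_j)$. Their volumes are
bounded below, and $v$ is bounded on them. The segment inequality of
Cheeger--Colding \cite[Theorem 2.11]{CC} gives a minimizing geodesic joining
the two balls along which
\[
\int|\nabla\log(-v)|\leq C(r).
\]
Thus $v$ is bounded on this geodesic, independently of $j$. The geodesic
therefore lies over a fixed compact subset of $W^\circ$, where the metrics
converge smoothly. It follows that $d^\circ(x,x')\leq d(x,x')+4r$. Let $r\to0$,
and use the density of $\{\sigma\neq0\}$ in $W^\circ$.
\end{proof}

\section{Convergence and test configurations}\label{sec:convergence}

\subsection{Orbits near a reductive stabilizer}

The following lemma is the slice argument of \cite[Section 5.2]{Donaldson},
\cite{CSW} and \cite[Section 4.3]{LWZ}. We include its short proof.

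\begin{lemma}\label{lem:slice}
Let $O$ be a $G$-orbit in the projective space $\PP$ of a representation of
$G$. Let $p\in\overline O$ have reductive stabilizer $\Gamma$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every $q\in\overline O$ sufficiently close to $p$ satisfies
$p\in\overline{Gq}$.
\item There are $q\in O$ and a one-parameter subgroup $\lambda$ of $\Gamma$
such that $\lim_{z\to0}\lambda(z)q=p$.
\end{enumerate}
\end{lemma}

\begin{proof}
By reductivity, $p$ is the origin of a $\Gamma$-invariant affine chart on which
$\Gamma$ acts linearly. In this chart choose an invariant complement $L$ to
$T_p(Gp)$. The action map $G\times L\to\PP$ is a submersion on $G\times L'$,
for a $\Gamma$-invariant Zariski open neighborhood $L'$ of the origin. Its
fibres have dimension $\dim\Gamma$.

A submersion is open, so $O\cap L'$ is dense in $\overline O\cap L'$. Also
$O\cap L'$ is smooth, and at each of its points $q$ it has dimension
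\[
\dim O+\dim\Gamma-\dim G=\dim\Gamma-\dim\Stab_G(q)\leq\dim\Gamma q .
\]
Hence the $\Gamma$-orbits in $O\cap L'$ are open in it, and there are finitely
many of them.

Near the origin, $\overline O\cap L'$ is covered by the closures of those
orbits whose closure contains the origin. Every $\Gamma$-invariant polynomial
on $L$ takes its value at the origin on these closures. By the Hilbert--Mumford
criterion, each of their points tends to the origin under some one-parameter
subgroup of $\Gamma$. This proves (b). It also proves (a), because every point
of $\overline O$ near $p$ is a $G$-translate of a point of
$\overline O\cap L'$ near the origin.
\end{proof}

\subsection{Uniqueness of the limit}

Let $\mathcal A$ be a compact connected set of K\"ahler forms in
$2\pi c_1(X)$, in the $C^\infty$ topology. For $\epsilon>0$, let
$\mathscr C_\epsilon\subset Gp_0$ be the set of all points \eqref{eq:point}
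with $R-\epsilon<t<R$, with $\alpha\in\mathcal A$, and with an arbitrary
orthonormal basis. Put
\[
\mathscr C=\bigcap_{\epsilon>0}\overline{\mathscr C_\epsilon}\subset\overline{Gp_0}.
\]
Each $\mathscr C_\epsilon$ is connected, because solutions depend continuously
on $(t,\alpha)$ and $\UU$ is connected. So $\mathscr C$ is nonempty, compact,
connected and $\UU$-invariant. By Proposition~\ref{prop:limit}, each of its
points is $\alpha$-Einstein for some $\alpha\in\mathcal A$.

\begin{proposition}\label{prop:orbit}
The set $\mathscr C$ is contained in one $G$-orbit.
\end{proposition}

\begin{proof}
Choose $p\in\mathscr C$ whose orbit has the largest dimension. We show that
$\mathscr C\cap Gp$ is open and closed in $\mathscr C$.

Let $p'\in\mathscr C\cap Gp$. Its stabilizer is reductive by
Lemma~\ref{lem:points}. By Lemma~\ref{lem:slice}(a), every nearby
$q\in\mathscr C$ satisfies $Gp\subset\overline{Gq}$. An orbit in the boundary
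of $Gq$ has smaller dimension than $Gq$, so $Gq=Gp$. This proves openness.

Now let $g_jp\in\mathscr C$ converge. These points are $\alpha_j$-Einstein with
$\alpha_j\in\mathcal A$. Pull their metrics back by $g_j$ to the quasimap
defined by $p$. By Proposition~\ref{prop:bounded}, after $g_j$ is multiplied on
the right by an element of $\Stab_G(p)$, the resulting $L^2$ products are
uniformly equivalent to that of $p$. The basis $g_j\xi$ is orthonormal up to
scale for the $j$th product. Therefore $g_j$ is bounded in $PGL(N+1,\C)$, and
the limit lies in $Gp$. This proves closedness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, parts \textup{(1)} and \textup{(2)}]
Take $\mathcal A$ to be the segment between two K\"ahler forms.
Proposition~\ref{prop:orbit} shows that all limit points for the two forms lie
in one orbit. Hence there is one orbit $Gp$ containing the limit points for
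every $\alpha$. It defines the quasimap $(W,\tau)$ up to isomorphism.

Next take $\mathcal A=\{\alpha\}$. All points of $\mathscr C$ are
$\alpha$-Einstein and lie in this orbit. By Lemma~\ref{lem:points},
$\mathscr C$ is a single $\UU$-orbit. We may therefore choose the orthonormal
bases so that the points \eqref{eq:point} converge as $t\to R$.
Propositions~\ref{prop:limit} and \ref{prop:distance}, applied to every
sequence $t_j\to R$, give the convergence in part (1). The metric is unique up
to $\Aut(W,\tau)$ by Lemma~\ref{lem:aut}.

If $\alpha_j\to\alpha$, take for $\mathcal A$ the union of the segments from
$\alpha$ to the $\alpha_j$. This set is compact and connected. Every limit
point of the sequence with parameters $(t_j,\alpha_j)$ is $\alpha$-Einstein and
lies in $Gp$. So it belongs to the same $\UU$-orbit.

Finally, suppose that $\alpha$ and $\alpha'$ have the same restriction to
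$Z_{\reg}$. Then $f_\alpha-f_{\alpha'}$ is pluriharmonic on a resolution of the
irreducible variety $Z$, hence constant on $Z$. So $\psi_{\alpha,\tau}$ and
$\psi_{\alpha',\tau}$ differ by a constant, and they have the same Einstein
metrics.
\end{proof}

\begin{remark}
The measure $\nu_\alpha=V^{-1}\pi_*\omega_\infty^n$ does not change when
$\omega_\infty$ is moved by $\Aut(W,\tau)$. Its support is $Z$, since
$\omega_\infty^n$ is a positive volume form on $W^\circ$. By
Proposition~\ref{prop:limit} and part (2),
\begin{equation}\label{eq:measure}
V^{-1}\omega_j^n\longrightarrow\nu_\alpha
\qquad\text{whenever }(t_j,\alpha_j)\to(R,\alpha).
\end{equation}
Replacing $\alpha$ by its pullback under an automorphism of $X$ shows that $Z$
is invariant under $\Aut(X)$.
\end{remark}

\subsection{A test configuration for the limit}

The link between subsequential limits and $\delta(X)$ was found in
\cite{DaSz,RS,BLZ}. In our setting it takes the following form.

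\begin{proof}[Proof of Theorem~\ref{thm:main}, part \textup{(3)}]
Let $p=(W,[B])$ be a limit point. It does not belong to $Gp_0$. Otherwise
$(W,\tau)\simeq(X,e)$, and $\omega_\infty$ would be a smooth solution of
\eqref{eq:path} at $t=R$.

By Lemma~\ref{lem:slice}(b), there are $g\in G$ and a one-parameter subgroup
$\lambda\subset\Stab_G(p)$ with $\lambda(z)gp_0\to p$ as $z\to0$. The family
$\lambda(z)gX$ extends to a test configuration $\mathcal X$ with central fibre
$W$. It is special because $W$ is $\Q$-Fano. The subgroup $\lambda$ is not
scalar, since $p\notin Gp_0$. As $W$ spans $\PP^N$, it acts nontrivially on
$W$. It preserves $\pi$, so $\dim Z<n$.

The projection $\mathcal X\dashrightarrow X$ is given by the matrix
$g^{-1}\lambda(z)^{-1}$. After multiplication by a power of $z$, this matrix
extends holomorphically to $z=0$, with value a nonzero multiple of $B$. Thus
the projection is regular along $W^\circ$ and restricts there to $\pi$. The
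valuation $v$ on $X$ induced by the central fibre therefore has center $Z$.

We use the standard description of a special test configuration
\cite[Sections 4--5]{BHJ}. The anticanonical ring of $W$ is the graded ring of
$v$. For the canonical linearization, and up to an overall sign, the initial
term of $s\in H^0(X,-kK_X)$ has weight $v(s)-kA(v)$. The mean weight divided by
$k$ thus tends to $S(v)-A(v)$, and this is the slope of $E$ along $\lambda$
\cite{BHJ2}. The nonzero components of $\tau$ are initial terms of those $e_i$
on which $v$ is smallest. That value is zero, as the $e_i$ have no common zero.

Write $\psi=\psi_{\alpha,\tau}$. With a suitable real parameter $r$ along
$\lambda$, we have shown that
\[
E(\lambda_r^*\phi)=E(\phi)+r\bigl(S(v)-A(v)\bigr),\qquad
\lambda_r^*\psi=\psi-rA(v).
\]
A change of variables in the integral now gives
\[
D_{R,\psi}(\lambda_r^*\phi)-D_{R,\psi}(\phi)=r\Bigl(\frac{A(v)}R-S(v)\Bigr).
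\]
The left side vanishes because $\lambda$ permutes the minimizers. Hence
$A(v)/S(v)=R=\delta(X)$.
\end{proof}

\section{Concentration on the minimal center}\label{sec:center}

It remains to show that $Z$ lies in the center of every optimal divisor. We
work on $X$, fix $\alpha$, and write $\psi=\psi_\alpha$ and $D_t=D_{t,\psi}$.
For a bounded psh weight $\chi$, let $\nu_t(\chi)$ be the probability measure
proportional to $e^{-t\chi-(1-t)\psi}$. Thus $\nu_t(\phi_t)=\omega_t^n/V$.

\subsection{Almost minimizers}

\begin{lemma}\label{lem:almost}
Let $\chi_t$ be bounded psh weights with $D_t(\chi_t)-D_t(\phi_t)\to0$ as
$t\to R$. Then $\nu_t(\chi_t)\to\nu_\alpha$ weakly.
\end{lemma}

\begin{proof}
Fix $g\in C^\infty(X)$. For small $a\geq0$ the form $\alpha+a\ddc g$ is
K\"ahler. Let $M_t(a)$ be the minimum of $D_{t,\psi+ag}$. The minimizer depends
smoothly on $a$, so $M_t'(a)$ is $(1-t)/t$ times the integral of $g$ against
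its normalized volume form. By \eqref{eq:measure},
\[
M_t(a)-M_t(0)=\frac{(1-t)a}t\Bigl(\int g\,d\nu_\alpha+o(1)\Bigr)
\qquad\text{as }(t,a)\to(R,0).
\]
On the other hand, Jensen's inequality gives
\[
M_t(a)\leq D_t(\chi_t)-\frac1t\log\int e^{-(1-t)ag}\,d\nu_t(\chi_t)
\leq D_t(\chi_t)+\frac{(1-t)a}t\int g\,d\nu_t(\chi_t).
\]
Let $t\to R$ and then $a\to0$. We obtain
$\liminf\int g\,d\nu_t(\chi_t)\geq\int g\,d\nu_\alpha$. Apply this to $g$ and
to $-g$.
\end{proof}

\begin{lemma}\label{lem:integrable}
Let $\sigma$ be a homogeneous polynomial of degree $k$ that does not vanish
identically on $Z$. Define $g_\sigma=\log|\sigma(e)|^2-mk\psi$ on $X$. There
are $\kappa>0$ and $C$ such that, for all $t$ close to $R$,
\[
\int e^{-\kappa g_\sigma}\,d\nu_t(\phi_t)\leq C .
\]
\end{lemma}

\begin{proof}
Choose the bases so that the matrices $\widehat B_t$, of operator norm one,
converge to $B$. Identify $X$ with $\iota_t(X)$. Then
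\[
g_\sigma\geq v_t-C,\qquad
v_t=\log\frac{|\sigma(\widehat B_t\xi)|^2}{|\xi|^{2k}} .
\]
By \eqref{eq:partial}, there are fixed constants $c,C>0$ such that
$w=c(v_t-C)$ is nonpositive and $\omega_t$-psh. The limit $\sigma(\tau)$ does
not vanish identically on $W$, and no volume is lost. So there is $r_0$,
independent of $t$ near $R$, such that the open set $\{w>-r_0\}$ has
$\omega_t^n$-measure at least $V/2$.

For $r\geq r_0$, put $w_r=\max\{w/2,-r\}$ and $\eta=\omega_t+\ddc w_r$. On
$\{w>-r_0\}$ we have $\eta\geq\omega_t/2$. Each measure
$\eta^i\wedge\omega_t^{n-i}$ therefore gives this set mass at least $\theta V$,
where $\theta=2^{-n-1}$. It follows that
\[
E(\phi_t+w_r)-E(\phi_t)=\frac1{(n+1)V}\sum_{i=0}^n\int w_r\,\eta^i\wedge\omega_t^{n-i}
\geq-(1-\theta)r-r_0 .
\]
Since $\phi_t$ minimizes $D_t$,
\[
e^{tr}\,\nu_t(\phi_t)\{w\leq-2r\}\leq\int e^{-tw_r}\,d\nu_t(\phi_t)
\leq e^{t(1-\theta)r+r_0}.
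\]
This uniform exponential tail bound proves the lemma.
\end{proof}

\subsection{The ray of an optimal divisor}

Let $F$ be a prime divisor over $X$, with pseudoeffective threshold $T$ for
$-K_X$. Given a smooth positive weight $\phi$ and $0\leq x<T$, let $P_x$ be the
largest psh weight below $\phi$ whose generic Lelong number along $F$ is at
least $x$. By Ross--Witt Nystr\"om \cite{RWN}, see also \cite{DX}, the
regularized supremum
\[
\phi^r=\Bigl(\sup_{0\leq x<T}(P_x+xr)\Bigr)^*,\qquad r\geq0,
\]
is a bounded geodesic ray, and
\begin{equation}\label{eq:ray}
\phi\leq\phi^r\leq\phi+Tr,\qquad E(\phi^r)=E(\phi)+rS(F).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part \textup{(4)}]
Convergence of the measures is \eqref{eq:measure}. Let $A(F)=R\,S(F)$, and
suppose that the center of $F$ does not contain $Z$. Choose $\sigma$ as in
Lemma~\ref{lem:integrable} that vanishes on this center. Fix $\epsilon_0>0$
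with $2\epsilon_0\leq\kappa$ and $mk\epsilon_0\leq1$. For
$\epsilon\in\{0,\epsilon_0\}$ the weight $\psi+\epsilon g_\sigma$ is psh, and it
satisfies the integrability hypothesis of Theorem~\ref{thm:berndtsson}.

Fix $t$ near $R$, and let $\phi_t^r$ be the ray of $F$ starting at $\phi_t$.
Take a closed unit polydisc at a general point of $F$ on a smooth model, with
$F=\{z_1=0\}$. The maximum principle in $z_1$ gives
$P_x\leq x\log|z_1|^2+C_t$ for all $x$. So $\phi_t^r\leq C_t$ on
$\{|z_1|^2<e^{-r}\}$. On this region $g_\sigma\leq-r+C$. Its volume, for a
volume form pulled back from $X$, is at least $ce^{-rA(F)}$. With
\eqref{eq:ray}, this gives
\[
D_{t,\psi+\epsilon g_\sigma}(\phi_t^r)\leq C_t+r\,\Lambda(t,\epsilon),\qquad
\Lambda(t,\epsilon)=\frac{A(F)-(1-t)\epsilon}t-S(F).
\]
The left side is convex in $r$. Its increment on $[0,1]$ is thus at most its
slope at infinity, and the constant $C_t$ disappears:
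\begin{equation}\label{eq:increment}
D_{t,\psi+\epsilon g_\sigma}(\phi_t^1)-D_{t,\psi+\epsilon g_\sigma}(\phi_t)
\leq\Lambda(t,\epsilon).
\end{equation}

For $\epsilon=0$, the left side is nonnegative and $\Lambda(t,0)\to0$.
Lemma~\ref{lem:almost} gives $\nu_t(\phi_t^1)\to\nu_\alpha$. Now put
\[
I_t(\chi)=\int e^{-(1-t)\epsilon_0g_\sigma}\,d\nu_t(\chi).
\]
By \eqref{eq:ray} we have $\nu_t(\phi_t^1)\leq e^T\nu_t(\phi_t)$. So
Lemma~\ref{lem:integrable} bounds the integrand in $L^2$ for both measures. The
integrand is continuous with values in $(0,\infty]$, and is bounded away from
zero. By truncation, $I_t(\phi_t)$ and $I_t(\phi_t^1)$ have the same finite
positive limit.

However, $D_{t,\psi+\epsilon_0g_\sigma}=D_t-\frac1t\log I_t$. Using
\eqref{eq:increment} with $\epsilon=\epsilon_0$, and
$D_t(\phi_t^1)\geq D_t(\phi_t)$, we obtain
\[
\log\frac{I_t(\phi_t^1)}{I_t(\phi_t)}\geq-t\Lambda(t,\epsilon_0)
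\longrightarrow(1-R)\epsilon_0>0 .
\]
This is a contradiction. Hence $Z$ lies in the center of every prime divisor
computing $\delta(X)$. By part (3), it is itself such a center.
\end{proof}

\section{Examples on del Pezzo surfaces}\label{sec:examples}

Two del Pezzo surfaces are K-unstable. For invariant forms $\alpha$, limits on
them were found in \cite{SZ,Li}. Theorem~\ref{thm:main} gives the limit of the
whole path for every $\alpha$.

Both surfaces are toric. In both cases the only irreducible proper subvariety
invariant under the automorphism group is a toric curve, which must therefore
be $Z$. The valuation in part (3) is then a multiple of $\ord_Z$, and
$R=1/S(Z)$. The torus grading identifies the graded ring of this valuation with
the anticanonical ring, so $W\simeq X$. The components of $\tau$ span the
monomial sections that do not vanish on $Z$.

\subsection{The first Hirzebruch surface}

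Let $X$ be the blow-up of $\PP^2$ at $[0:0:1]$, with coordinates $[x:y:z]$.
Then $Z$ is the exceptional curve, and
\[
S(Z)=\frac18\int_0^2\bigl(9-(1+a)^2\bigr)\,da=\frac76 .
\]
The relevant monomials are $z^{2m}x^iy^{m-i}$. Thus $\pi$ is the ruling
$X\to Z$, and $\tau$ vanishes to order $2m$ along $\ell=\{z=0\}$. For every
$\alpha$, the path converges as $t\to6/7$ to a solution of
\[
\Ric\omega_\infty=\frac67\,\omega_\infty+\frac17\,\pi^*(\alpha|_Z)+\frac27\,2\pi[\ell].
\]
The volume forms $\omega_t^2$ converge to a measure on the exceptional curve.

\subsection{The surface of degree seven}

Let $X$ be the blow-up of $\PP^2$ at $[1:0:0]$ and $[0:1:0]$. Then $Z$ is the
strict transform of $\{z=0\}$, and
\[
S(Z)=\frac17\Bigl(\int_0^1(7-2a-a^2)\,da+\int_1^3(3-a)^2\,da\Bigr)=\frac{25}{21}.
\]
The relevant monomials are $(xy)^mx^iy^{m-i}$. The map $\pi$ is the projection
from $[0:0:1]$ to $Z$, so it has a point of indeterminacy. Let $\ell_1$ and
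$\ell_2$ be the strict transforms of $\{x=0\}$ and $\{y=0\}$. For every
$\alpha$, the path converges as $t\to21/25$ to a solution of
\[
\Ric\omega_\infty=\frac{21}{25}\,\omega_\infty
+\frac4{25}\Bigl(\pi^*(\alpha|_Z)+2\pi[\ell_1]+2\pi[\ell_2]\Bigr).
\]

\end{document}
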